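\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{qn}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\Gamma}
\newcommand{\til}{\widetilde}
\newcommand{\bs}{\backslash}
\newcommand{\ddb}{i\partial\overline\partial}

\begin{document}

\title{Spherical classes and Hodge structures for projective groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth complex projective surface $X$ for which the image of the
Hurewicz map $\pi_2(X)\otimes\Q\to H_2(X,\Q)$ is not a sub-Hodge structure.
Equivalently, $H^2(\pi_1(X),\Q)$ is not a sub-Hodge structure of $H^2(X,\Q)$.
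The fundamental group of $X$ is word hyperbolic, and its universal cover is
holomorphically convex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

Let $X$ be a smooth complex projective variety with fundamental group $G$. A basic
question in the Hodge theory of homotopy types asks whether the image of the Hurewicz
map $\pi_2(X)\otimes\Q\to H_2(X,\Q)$ is a sub-Hodge structure. The annihilator of this
image is $H^2(G,\Q)$, so the question is whether the second cohomology of a projective
group inherits the Hodge decomposition of $X$.

Morgan \cite{Mo} put mixed Hodge structures on the homotopy groups of simply connected
varieties. Katzarkov, Pantev and To\"en \cite{KPT} took up the question for varieties
with arbitrary fundamental group. Their Hodge decomposition of the schematic homotopy
type gives a positive answer when $G$ is algebraically good, as finite groups, free
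abelian groups and surface groups are; see also \cite{Pr}. To our knowledge the general
case has remained open. We show that the answer is negative.

\begin{theorem}[{See Theorem \ref{main}}]\label{intro1}
There is a smooth complex projective surface $X$ such that the image of
$\pi_2(X)\otimes\Q\to H_2(X,\Q)$ is not a sub-Hodge structure. The group $\pi_1(X)$ is
word hyperbolic, and the universal cover of $X$ is holomorphically convex.
\end{theorem}

Projective surfaces whose universal cover is not holomorphically convex have recently
been announced \cite{OAI}. The last assertion of the theorem shows that the phenomenon
found here is a different one: it occurs among the holomorphically convex groups of
Biswas and Mj \cite{BM}. It can be seen on a single differential form.

\begin{cor}[{See Corollary \ref{form}}]
The surface $X$ carries a holomorphic $2$-form whose real part becomes exact on the
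universal cover and whose imaginary part does not.
\end{cor}

The failure persists in finite covers, and for group cohomology it occurs in every
degree greater than one.

\begin{prop}[{See Proposition \ref{higher}}]
No connected finite \'etale cover of $X$ has a Hurewicz image in degree two which is a
sub-Hodge structure. For each $k\geq2$ there is a smooth projective variety $X_k$ such
that the image of $H^k(\pi_1(X_k),\Q)\to H^k(X_k,\Q)$ is not a sub-Hodge structure.
\end{prop}

One step of our proof parallels \cite[Propositions 3.4 and 4.5]{BM}. There the universal cover
is replaced by a Stein surface on which $G$ still acts properly and cocompactly. The
reduced homology of that surface lies in degree two, and a spectral sequence with two
rows compares it with the cohomology of $G$. Biswas and Mj take coefficients in $\Z G$
and deduce that $H^2(G,\Z G)$ is free abelian. We take trivial coefficients, and
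construct a Stein surface whose second homology is spanned by the translates of one
Lagrangian sphere. The proof has four steps:
\begin{enumerate}
\item we find ball quotients in which a real $(2,3,7)$ triangle orbifold has an
arbitrarily wide collar (Section \ref{lattice});
\item we kill the triangle group, using the theory of rotating families \cite{DGO},
and show that the resulting quotient of the ball is Stein (Sections \ref{kill} and
\ref{stein});
\item we compute $H^2(G,\Q)$ from the spectral sequence and apply the Hodge index
theorem (Section \ref{coh});
\item we realize $G$ by a smooth projective surface (Section \ref{proj}).
\end{enumerate}
Coning off a totally geodesic submanifold with a wide collar is an idea of Mosher and
Sageev \cite{MS}. What matters here is that the subgroup being killed is generated by
elements with isolated fixed points. The relations can therefore be imposed by an
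algebraic operation, although the surface that they collapse is not a complex curve.

\section{Preliminaries}

\subsection{Spherical classes}

Homology and cohomology have rational coefficients unless others are indicated. For a
connected complex $X$, the \textbf{spherical subspace} $S(X)\subset H_2(X)$ is the span
of the image of the Hurewicz map. By Hopf's theorem, $H^2(\pi_1(X))$ injects into
$H^2(X)$, and its image is the annihilator of $S(X)$. The two forms of the following
question are therefore equivalent.

\begin{qn}\label{question}
Let $X$ be a smooth complex projective variety. Is $S(X)$ a sub-Hodge structure of
$H_2(X)$? Is $H^2(\pi_1(X))$ a sub-Hodge structure of $H^2(X)$?
\end{qn}

A complex space is \textbf{holomorphically convex} if and only if it has a proper
holomorphic map to a Stein space. We use Narasimhan's criterion: a complex space with a
continuous strictly plurisubharmonic exhaustion function is Stein \cite{Na,FN}.

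\subsection{Rotating families}

Let a group $\Ga$ act by isometries on a $\delta_0$-hyperbolic geodesic space $W$, where
$\delta_0>0$. A \textbf{rotating family} consists of a $\Ga$-invariant set of points,
called \textbf{apices}, and a subgroup $\Ga_a$ fixing each apex $a$, such that
$\Ga_{ga}=g\Ga_ag^{-1}$. It is \textbf{very rotating} if the following holds for every
apex $a$ and every $h\in\Ga_a\setminus\{1\}$: whenever
\[
d(x,a),\ d(y,a)\in[20\delta_0,40\delta_0]\quad\text{and}\quad d(hx,y)\leq15\delta_0,
\]
every geodesic from $x$ to $y$ contains $a$. The next theorem goes back to Gromov.

\begin{theorem}[{\cite[Section 5]{DGO}}]\label{dgo}
There is a universal constant $\lambda\geq200$ with the following property. Suppose
that the apices of a very rotating family are at mutual distance at least
$\lambda\delta_0$, and let $N$ be generated by the groups $\Ga_a$. Then:
\begin{enumerate}
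\item $N$ is the free product of some of the groups $\Ga_a$;
\item every element of $N$ either lies in some $\Ga_a$, or translates along a geodesic
line passing through an apex;
\item $N\bs W$ is $\lambda\delta_0$-hyperbolic.
\end{enumerate}
\end{theorem}

We also need the uniform hyperbolicity of coned-off graphs.

\begin{theorem}[{\cite[Proposition 2.6]{KR}}]\label{kr}
Take a $\delta$-hyperbolic graph and a family of connected $C$-quasiconvex subgraphs.
Add an edge between any two vertices lying in a common member of the family. The
resulting graph is hyperbolic, with a constant depending only on $\delta$ and $C$.
\end{theorem}

\section{A Stein quotient of the ball}

\subsection{The lattices}\label{lattice}

Put $c=2\cos(\pi/7)$, a root of $t^3-t^2-2t+1$, and
\[
A=\begin{pmatrix}2&-1&0\\-1&2&-c\\0&-c&2\end{pmatrix}.\]
Since $\det A=2(3-c^2)$, this matrix has signature $(2,1)$, and its two other Galois
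conjugates are positive definite. Let $\B$ be the ball of negative lines for the
Hermitian form $\langle x,y\rangle=\overline y^{\,t}Ax$ on $\C^3$, with the distance
\[
\cosh d(x,y)=\frac{|\langle x,y\rangle|}{\sqrt{\langle x,x\rangle\langle y,y\rangle}}.
\]
Its sectional curvatures lie in $[-4,-1]$. The real negative lines form a totally
geodesic Lagrangian plane $Y\subset\B$.

The group
\[
\Lambda=\{g\in{\rm SL}_3(\Z[c,i]):\overline g^{\,t}Ag=A\}
\]
is a cocompact arithmetic lattice in ${\rm SU}(2,1)$. It acts effectively on $\B$,
because $\Q(c,i)$ contains no primitive cube root of unity. The reflections
$r_j(x)=x-(e_j^tAx)e_j$, for $j=1,2,3$, generate the Coxeter group of the hyperbolic
triangle with angles $\pi/2,\pi/3,\pi/7$. Let $P\subset\Lambda$ be its subgroup of
index two consisting of the elements of determinant one. Then $P$ is the $(2,3,7)$
triangle group. It is generated by elements of finite order, and
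\[
\Sigma=P\bs Y
\]
is an oriented $2$-sphere with three cone points.

Let $\Lambda(7^m)$ be the kernel of reduction modulo $7^m$, and set
\[
\Ga_m=P\cdot\Lambda(7^m),\qquad m\geq1.
\]
The next lemma is an instance of the separation argument of Millson \cite{Mi} and Long
\cite{Lo}.

\begin{lemma}\label{collar}
Let $D>0$. For all sufficiently large $m$, every $g\in\Ga_m$ with $d(Y,gY)\leq D$
belongs to $P$.
\end{lemma}

\begin{proof}
We first show that $\bigcap_m\Ga_m=P$. An element $g$ of the intersection is congruent
to $\overline g$ modulo every power of $7$, so it is real. The real matrices in
$\Lambda$ act faithfully and discretely on $Y$. Since $P$ has the least covolume of any
Fuchsian group, these matrices form the group $P\cup P\cdot(-r_1)$.

Reduce by the homomorphism $\Z[c]\to\mathbb F_7$ sending $c$ to $-2$. The quadratic form
$\frac12x^tAx$ stays nondegenerate and takes the value $1$ on each $e_j$. Hence the
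spinor norm is trivial on the reductions of the $r_j$, and so on that of $P$. The
spinor norm of $-I$ is $\det(A/2)=-1/4$, which is not a square in $\mathbb F_7$. As $g$
is congruent modulo $7$ to an element of $P$, it cannot lie in $P\cdot(-r_1)$. Thus
$g\in P$.

Because $P$ acts cocompactly on $Y$, the elements $g\in\Lambda$ with $d(Y,gY)\leq D$
form finitely many double cosets $PgP$. The groups $\Ga_m$ decrease to $P$ and are
unions of such double cosets. For large $m$ only the trivial one remains.
\end{proof}

\begin{lemma}\label{disp}
Every nontrivial element of $P$ acts freely on $\B\setminus Y$. There is $s>1$ such
that, for $x,y\in\B$ and $h\in P\setminus\{1\}$, at least one of the segments $[x,y]$
and $[x,hy]$ contains a point at distance less than $s$ from $Y$. In particular,
\begin{equation}\label{move}
d(x,hx)\geq2d(x,Y)-2s.
\end{equation}
\end{lemma}

\begin{proof}
A nontrivial element of $P$ with a fixed point has finite order. It is therefore a
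rotation of $Y$ about a point $p$, through an angle $\theta\notin2\pi\Z$. Its
eigenvalues on $T_p\B=T_pY\otimes\C$ are $e^{\pm i\theta}$, so $p$ is its only fixed
point.

Let $K$ be the closed $1$-neighbourhood of $Y$. The action of $P$ on $\partial K$ is
free, proper and cocompact. Hence there is $\epsilon>0$ such that every nontrivial
element of $P$ moves every point of $\partial K$ by at least $\epsilon$.

Let $\Pi$ be the nearest point projection to the convex set $K$. Along a unit speed
geodesic segment outside $K$, let $f(t)$ be the distance to $K$. Since the curvature is
at most $-1$, we have $(\sinh f)''\geq\sinh f$, and $\Pi$ multiplies speed by at most
$1/\cosh f$. If $f$ attains its minimum at $t_0$, then
$\sinh f(t)\geq\sinh f(t_0)\cosh(t-t_0)$. The projected segment therefore has length at
most $\pi/\sinh f(t_0)$.

Choose $s$ with $\pi/\sinh(s-1)<\epsilon/2$. If both segments stayed at distance at
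least $s$ from $Y$, then $\Pi(y)$ and $\Pi(hy)=h\Pi(y)$ would be points of $\partial K$
at distance less than $\epsilon$, which is impossible. Taking $y=x$ gives
\eqref{move}.
\end{proof}

\subsection{Killing the triangle group}\label{kill}

Write $\Ga=\Ga_m$, and let $N$ be the normal closure of $P$ in $\Ga$. Put
\[
G=\Ga/N,\qquad V=\Ga\bs\B,\qquad\til V=N\bs\B,\qquad Q=P\bs\B.
\]
The three spaces are normal complex surfaces, and we give them their quotient metrics.
The group $G$ acts properly and cocompactly on $\til V$, with quotient $V$. Note that
$Q$ does not depend on $m$.

\begin{prop}\label{fill}
There is $\delta>0$ with the following property. Given $R>0$, for all sufficiently
large $m$:
\begin{enumerate}
\item $N$ is a free product of conjugates of $P$ by elements of $\Ga$;
\item geodesic triangles in $\til V$ are $\delta$-slim, so $G$ is word hyperbolic;
\item every open ball of radius $R$ in $\til V$ is biholomorphically isometric to a
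ball in $Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r>0$ and $D>2r+1$, and take $m$ as in Lemma \ref{collar}. The stabilizer of $Y$ in
$\Ga$ is then $P$. Call the closed $r$-neighbourhoods of the planes $gY$, $g\in\Ga$,
\emph{tubes}. They are convex and at mutual distance at least $D-2r>1$. Let $W$ be the
metric space obtained from $\B$ by collapsing each tube to a point, which will be an
apex.

The space $W$ is geodesic. Indeed, a distance in $W$ is an infimum over chains of
segments joining successive tubes, and a chain of length $L$ visits at most $L+1$
tubes. The tubes form a locally finite family. The distances between them are attained
and take finitely many values below any bound, because $P$ is cocompact on $Y$. So the
infimum is attained.

Form the graph whose vertices are the points of $\B$, two of them being adjacent if
their distance is at most one. It is hyperbolic, and the tubes span connected,
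uniformly quasiconvex subgraphs. By the bound on the number of tubes in a chain, the
graph obtained in Theorem \ref{kr} is quasi-isometric to $W$ with universal constants.
Therefore $W$ is $\delta_0$-hyperbolic for some $\delta_0$ independent of $r$, $D$ and
$m$.

Now fix $r=s+50\delta_0$ and require $D-2r\geq\lambda\delta_0$. To the apex of $gY$
attach the group $gPg^{-1}$. We check that this family is very rotating. Let $a$ be the
apex of $Y$, and let $x,y,h$ be as in the definition. Suppose that some geodesic from
$x$ to $y$ misses $a$. It has length at most $80\delta_0$ and stays within $80\delta_0$
of $a$, so it misses all apices. It is thus a path in $\B$. A geodesic from $hx$ to $y$
also misses all apices. Hence $d(x,hx)\leq95\delta_0$ in $\B$. But $d(x,Y)\geq r$, so
\eqref{move} gives $d(x,hx)\geq100\delta_0$, a contradiction.

Theorem \ref{dgo}(1) now gives (1). The space $N\bs W$ is obtained from $\til V$ by
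collapsing the images of the tubes. These have diameter at most
$2r+\operatorname{diam}\Sigma$ and are at mutual distance greater than one. So
$\til V\to N\bs W$ is a quasi-isometry with constants independent of $m$, and (2)
follows from Theorem \ref{dgo}(3).

For (3), require in addition that $D>4R+2r$. Fix $x\in\B$, and suppose that
$n\in N\setminus\{1\}$ satisfies $d(x,nx)\leq4R$. An element translating along a line
of $W$ through an apex moves every point by at least $D-2r$. By Theorem \ref{dgo}(2),
$n$ therefore lies in some $gPg^{-1}$. By \eqref{move}, $d(x,gY)\leq s+2R$. At most one
translate of $Y$ is this close to $x$, since $D>2s+4R$.

Thus a single conjugate $P'$ of $P$ contains all $n\in N$ with $d(x,nx)\leq4R$. If
$y,z$ lie within $R$ of $x$, any $n\in N$ minimizing $d(y,nz)$ satisfies this
inequality. Hence $P'\bs\B\to\til V$ maps the ball of radius $R$ about the image of $x$
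isometrically onto the corresponding ball of $\til V$. A holomorphic bijection between
normal spaces is biholomorphic, and $P'\bs\B\cong Q$.
\end{proof}

\subsection{The Stein property}\label{stein}

This subsection is needed only for the assertion on holomorphic convexity in Theorem
\ref{intro1}. We approximate distance functions by plurisubharmonic functions, first on
$Q$ and then on $\til V$.

For $y\in\B$ put
\[
\phi_y(x)=\log\cosh d(x,y),\qquad\psi(x)=\tfrac12\log\cosh\bigl(2d(x,Y)\bigr).
\]
The form $\omega=\ddb\phi_y$ does not depend on $y$, and is a positive multiple of the
K\"ahler form of $\B$. Every point of $\B$ has a representative
$x=p\cosh t+iv\sinh t$, where $t=d(x,Y)$ and $p,v$ are real orthogonal vectors with
$\langle p,p\rangle=-1$ and $\langle v,v\rangle=1$. It follows that
\[
\psi(x)=\tfrac12\log\bigl(|x^tAx|/|\langle x,x\rangle|\bigr).
\]
Thus $\psi$ is a smooth $P$-invariant function with $\ddb\psi=\omega$. On quotients of
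$\B$, inequalities between forms are understood after lifting to $\B$.

\begin{lemma}\label{model}
There is $C_1>0$ such that for every $y\in Q$ there is a function $u_y$ on $Q$, with
smooth lift to $\B$, satisfying
\[
\tfrac12\omega\leq\ddb u_y\leq\omega,\qquad|u_y-d(\,\cdot\,,y)|\leq C_1.
\]
\end{lemma}

\begin{proof}
For $y\in\B$ set $w_y=\phi_y-\psi-d(y,Y)$. This function is pluriharmonic and
$2$-Lipschitz, and
\begin{equation}\label{w}
\bigl|w_y(x)-\bigl(d(x,y)-d(x,Y)-d(y,Y)\bigr)\bigr|\leq1.
\end{equation}
Every $z\in[x,y]$ satisfies $d(x,Y)+d(y,Y)\leq d(x,y)+2d(z,Y)$. So if
$w_y(x)\leq-2s-1$, then $[x,y]$ stays at distance at least $s$ from $Y$. By Lemma
\ref{disp}, for given $x$ and $y$ at most one $h\in P$ has $w_{hy}(x)\leq-2s-1$.

There is a universal constant $C$ with
$i\partial w_y\wedge\overline\partial w_y\leq C\omega$. Choose a smooth function
$\kappa:\mathbb R\to\mathbb R$ that vanishes on $[-2s-2,\infty)$, has derivative one
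near $-\infty$, and satisfies $-1/(2C)\leq\kappa''\leq0$. Define
\[
u_y=\psi+d(y,Y)+\sum_{h\in P}\kappa(w_{hy}).
\]
On any ball of radius $1/2$ at most one term of the sum is not identically zero. Hence
$u_y$ is smooth and $P$-invariant, and $\frac12\omega\leq\ddb u_y\leq\omega$.

The sum equals $\kappa(w)$, where $w=\inf_hw_{hy}$. By \eqref{w}, $w(x)$ differs by at
most one from $d_Q(x,y)-d(x,Y)-d(y,Y)$. The latter is at most
$\operatorname{diam}\Sigma$. The function $\kappa(t)-t$ is bounded on
$(-\infty,\operatorname{diam}\Sigma+1]$, and $\psi-d(\,\cdot\,,Y)$ is bounded on $\B$.
This gives the second estimate, with a constant independent of $y$.
\end{proof}

\begin{prop}\label{isstein}
For all sufficiently large $m$, the space $\til V$ is Stein.
\end{prop}

\begin{proof}
We patch the functions of Lemma \ref{model} by taking maxima, as in \cite{Ri}. Put
$C_2=2\delta+2C_1$ and fix $R>8C_2+2$. Take $m$ so large that Proposition \ref{fill}
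holds for balls of radius $3R$. Choose $o\in\til V$, and let $\rho=d(o,\,\cdot\,)$.

For $x\in\til V$, let $y$ be the point at distance $\min\{2R,\rho(x)\}$ from $x$ on a
geodesic $[x,o]$. We claim that for $z\in B(x,R)$,
\begin{equation}\label{tree}
\rho(z)\leq d(z,y)+\rho(y)\leq\rho(z)+2\delta.
\end{equation}
This is clear if $y=o$. Otherwise $y$ is at distance at least $R>\delta$ from $[x,z]$.
It is then within $\delta$ of $[z,o]$, and \eqref{tree} follows.

Identify $B(x,3R)$ with a ball in $Q$, and on $B(x,R)$ define
\[
v_x=u_y+\rho(y)-\tfrac14u_x.
\]
By Lemma \ref{model} and \eqref{tree},
\[
\ddb v_x\geq\tfrac14\omega,\qquad
\bigl|v_x(z)-\rho(z)+\tfrac14d(x,z)\bigr|\leq C_2.
\]
The function $v_x$ is strictly plurisubharmonic also at a singular point. To see this,
subtract a small multiple of the squared norm of a local embedding. The difference is
plurisubharmonic on an orbifold chart, and hence on the normal quotient of that chart.

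Choose a locally finite set $\mathcal N\subset\til V$ such that every point is within
distance one of $\mathcal N$. Put
\[
\Phi(z)=\max\{v_x(z):x\in\mathcal N,\ d(x,z)<R\}.
\]
Then $\Phi\geq\rho-C_2-\frac14$. If $d(x,z)\geq R-1$, then
\[
v_x(z)\leq\rho(z)+C_2-\tfrac14(R-1)<\Phi(z).
\]
So near each point, $\Phi$ is the maximum of a fixed finite set of the functions $v_x$.
It is therefore a continuous strictly plurisubharmonic exhaustion, and Narasimhan's
criterion applies.
\end{proof}

From now on fix $m$ so large that Propositions \ref{fill} and \ref{isstein} apply, and
that Lemma \ref{collar} holds with $D=2$.

\section{The Hurewicz map}

\subsection{Second cohomology with rational coefficients}\label{coh}

Choose a torsion-free normal subgroup $\Delta\subset\Ga$ of finite index, and put
\[
F=\Ga/\Delta,\qquad M=\Delta\bs\B.
\]
Then $M$ is a smooth projective surface and $V=F\bs M$. In particular $V$ is a
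projective rational homology manifold, and $H^2(V)=H^2(M)^F$ as Hodge structures. By
Lemma \ref{collar}, the sphere $\Sigma$ is embedded in $V$.

\begin{prop}\label{h2}
The natural map $H^2(G)\to H^2(V)$ is injective, with image
\[
U=\{\alpha\in H^2(V):\alpha([\Sigma])=0\}.
\]
\end{prop}

\begin{proof}
The group $N$ acts properly on the contractible space $\B$, so $H_*(\til V)=H_*(N)$.
By Proposition \ref{fill}(1), in positive degrees this is a direct sum of the homology
groups of conjugates of $P$. Now $H_*(P)=H_*(\Sigma)$. Hence $H_q(\til V)=0$ for
$q\neq0,2$, and $H_2(\til V)$ is spanned by spheres of the form $gPg^{-1}\bs gY$. Each
of them maps to $[\Sigma]$ in $H_2(V)$.

As in \cite[Proposition 4.5]{BM}, consider the fibration $\til V\times_GEG\to BG$. The
stabilizers of $G$ on $\til V$ are finite, so its total space has the rational
cohomology of $V$. The spectral sequence
\[
H^p(G,H^q(\til V))\Longrightarrow H^{p+q}(V)
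\]
has only the rows $q=0$ and $q=2$. It yields the exact sequence
\[
0\longrightarrow H^2(G)\longrightarrow H^2(V)\longrightarrow H^2(\til V)^G.
\]
By the first paragraph, the kernel of the last map is $U$.
\end{proof}

Let $L\subset M$ be the preimage of $\Sigma$. The translates of $Y$ under $\Ga$ are
pairwise disjoint, and the stabilizer $P$ of $Y$ preserves its orientation. So $L$ is a
closed embedded Lagrangian surface, possibly disconnected, with an $F$-invariant
orientation. Let $\ell\in H^2(M)^F$ be its Poincar\'e dual.

\begin{prop}\label{nothodge}
The class $\ell$ is not of type $(1,1)$, and $U$ is not a sub-Hodge structure of
$H^2(V)$.
\end{prop}

\begin{proof}
The complex structure $J$ identifies the tangent and normal bundles of $L$. For a basis
$e_1,e_2$ of a tangent plane to $L$, the frame $(e_1,e_2,Je_1,Je_2)$ is negatively
oriented in $M$. Therefore
\[
\ell\cdot\ell=-\chi(L)=|F|/42>0.
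\]
Also $\ell\cdot[\omega]=0$, because $L$ is Lagrangian. By the Hodge index theorem, a
real $(1,1)$-class orthogonal to a K\"ahler class has nonpositive square. So $\ell$ is
not of type $(1,1)$.

The class $[L]$ maps to $|F|\,[\Sigma]$ in $H_2(V)$. Hence $U$ is the orthogonal
complement of $\ell$ in $H^2(M)^F$, and the intersection form on this space is
nondegenerate. If $U$ were a sub-Hodge structure, then so would be $U^\perp=\Q\ell$. A
rational Hodge structure of rank one and weight two has type $(1,1)$, which is a
contradiction.
\end{proof}

\subsection{Proof of the main theorem}\label{proj}

Resolving all singularities of $V$ would kill all the torsion of $\Ga$, whereas we wish
to kill only the torsion of $P$. We keep the rest by a variant of Serre's construction
\cite{Se} of varieties with finite fundamental group. Arguments of this kind for
orbifold fundamental groups are well known; compare \cite[Lemma 6]{HW}.

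\begin{prop}\label{realize}
There are a smooth projective surface $X$ with $\pi_1(X)=G$ and a surjective morphism
$f:X\to V$ that lifts to a $G$-equivariant holomorphic map $\til f:\til X\to\til V$,
where $\til X$ is the universal cover of $X$.
\end{prop}

\begin{proof}
Let $\PP$ be the projective space of the sum of three copies of the regular
representation of $F$. Every nontrivial element of $F$ has a nonempty fixed locus in
$\PP$, of codimension at least three. Set
\[
Z=\Ga\bs(\B\times\PP)=F\bs(M\times\PP).
\]
This is a projective variety with quotient singularities. The points with nontrivial
stabilizer have as image a closed subvariety of $Z$ of codimension at least three.

By Lemmas \ref{collar} and \ref{disp}, a point of $\B$ at distance less than one from
$Y$ has nontrivial stabilizer in $\Ga$ only if it is an elliptic point of $P$ on $Y$.
The subvariety above is therefore a disjoint union $E\sqcup E'$ of closed subvarieties,
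where $E$ is the part lying over the three cone points of $\Sigma$.

Write $Z\setminus E'=\Ga\bs\Omega$. The open set $\Omega\subset\B\times\PP$ is the
complement of a closed analytic subset of codimension at least three, so it is simply
connected. The elements of $\Ga$ with a fixed point in $\Omega$ are exactly the
conjugates of the elements of finite order in $P$. These generate $N$. By Armstrong's
theorem \cite{Ar}, the fundamental group of the quotient of a simply connected manifold
by a properly discontinuous group is that group modulo the subgroup generated by the
elements with fixed points. Thus $\pi_1(Z\setminus E')=G$, and the universal cover of
$Z\setminus E'$ is $N\bs\Omega$.

Choose a projective birational morphism $Z_1\to Z$ that resolves the singularities
along $E$ and is an isomorphism over $Z\setminus E$. Resolving quotient singularities
does not change the fundamental group \cite[Theorem 7.8]{Ko}. So $Z_1\setminus E'$ is a
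smooth quasi-projective variety with fundamental group $G$.

Embed $Z_1$ in a projective space, and let $X$ be a generic linear section of dimension
two. It misses $E'$ and is smooth. By the Lefschetz theorem for smooth quasi-projective
varieties \cite[Part II, Section 1.2]{GM}, the map
$\pi_1(X)\to\pi_1(Z_1\setminus E')$ is an isomorphism.

Let $f$ be the restriction to $X$ of $Z_1\to V$. Each fibre of $Z_1\to V$ has dimension
at least $\dim\PP$, which is the codimension of $X$. So $X$ meets every fibre, and $f$
is surjective. The required lift is the composition $\til X\to N\bs\Omega\to\til V$.
\end{proof}

\begin{theorem}\label{main}
For this surface $X$, the subspaces $H^2(G)\subset H^2(X)$ and $S(X)\subset H_2(X)$ are
not sub-Hodge structures. The group $G=\pi_1(X)$ is word hyperbolic, and $\til X$ is
holomorphically convex.
\end{theorem}

\begin{proof}
The morphism $f$ has positive degree, and $V$ satisfies rational Poincar\'e duality.
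Hence $f^*:H^2(V)\to H^2(X)$ is an injective morphism of Hodge structures. Since
$\til f$ is equivariant, the inclusion $H^2(G)\to H^2(X)$ is the composition of the map
in Proposition \ref{h2} with $f^*$. Its image is therefore $f^*U$.

If $f^*U$ were a sub-Hodge structure, then so would be its preimage $U$, contrary to
Proposition \ref{nothodge}. The assertion about $S(X)$ follows by taking annihilators.

The group $G$ is word hyperbolic by Proposition \ref{fill}. It acts properly and
cocompactly on both $\til X$ and $\til V$, so $\til f$ is proper. As $\til V$ is Stein,
$\til X$ is holomorphically convex.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{form}
There is a holomorphic $2$-form $\eta$ on $X$ such that the lift of
$\operatorname{Re}\eta$ to $\til X$ is exact and the lift of $\operatorname{Im}\eta$ is
not.
\end{cor}

\begin{proof}
By Proposition \ref{nothodge}, the component $\ell^{2,0}$ is nonzero, so
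$\ell\cdot\ell^{2,0}>0$. The class $\beta=i\ell^{2,0}$ lies in $H^{2,0}(V)$. Its real
part is orthogonal to $\ell$ and its imaginary part is not. Thus
$\operatorname{Re}\beta$ lies in $U\otimes\mathbb R$ and $\operatorname{Im}\beta$ does
not. Let $\eta$ be the holomorphic form representing $f^*\beta$. A real class on $X$
vanishes on $\til X$ exactly when it lies in $H^2(G,\mathbb R)=f^*U\otimes\mathbb R$.
\end{proof}

\begin{prop}\label{higher}
If $X'\to X$ is a connected finite \'etale cover, then $S(X')$ is not a sub-Hodge
structure. If $k\geq2$ and $T$ is an abelian variety of dimension $k$, then the image
of
\[
H^k(\pi_1(X\times T))\longrightarrow H^k(X\times T)
\]
is not a sub-Hodge structure.
\end{prop}

\begin{proof}
The morphism of Hodge structures $H_2(X')\to H_2(X)$ maps $S(X')$ onto $S(X)$. This
gives the first statement.

Let $I^j$ be the image of $H^j(G)$ in $H^j(X)$. The image in the second statement is
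$\bigoplus_jI^j\otimes H^{k-j}(T)$. If it were a sub-Hodge structure, then so would be
its K\"unneth component $I^2\otimes H^{k-2}(T)$. Contracting with the dual of
$H^{k-2}(T)$ would show that $I^2$ is a sub-Hodge structure, contrary to Theorem
\ref{main}.
\end{proof}

Our construction does not decide Question \ref{question} for varieties with linear
fundamental group. Nor does it show that the answer is negative for every compact
K\"ahler manifold with fundamental group $G$.

\end{document}
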